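# Exact ground-state energy of random K-XORSAT just above the satisfiability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\gamma N$ random parity constraints, each on $K$ out of $N$ Boolean variables, that is, the diluted $K$-spin glass at zero temperature. Above a threshold $\gamma_c$ a finite fraction of the constraints must be violated. For every $K\ge3$ we determine this fraction exactly on an interval of densities above $\gamma_c$, and prove that it is given by the cavity formula with one step of replica symmetry breaking. We also obtain the Laplace transform of the energy with respect to the couplings, which freezes at the Parisi parameter, and the critical behaviour of the energy. The proof counts locally optimal patterns of violated constraints. Its main step shows that such a pattern can be sampled while exposing only a small fraction of the hyper-graph.

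## I. Introduction

Gaussian elimination decides whether a linear system modulo 2 has a solution. When there is none, minimizing the number of violated equations is NP-hard. For random systems, the satisfiable phase is well understood, while much less has been proved about the optimum in the unsatisfiable one.

Ricci-Tersenghi, Weigt and Zecchina [1] studied this problem, now called XORSAT, under the name hyper-SAT. For $K=3$ they located the SAT/UNSAT transition at $\gamma_c=0.918$ by the replica method, and observed on small samples that the ground-state energy becomes positive continuously. The threshold has since been proved for all $K\ge3$ [2–4]. For the energy above it, Mézard, Ricci-Tersenghi and Zecchina [5] derived a formula with one step of replica symmetry breaking (1RSB), using the non-rigorous cavity method [6]; see also [7].

For even $K$, interpolation shows that this formula is a lower bound [8,9]. Again for even $K$, the recently proved Mézard–Parisi formula [10,11] expresses the free energy as an infimum over hierarchies of arbitrary depth, but does not say how many levels are needed. For $K$-SAT, one step gives the correct *threshold*, as shown for large $K$ by Ding, Sly and Sun [12] and for all $K\ge3$ by Achlioptas and Vorobyev [13]. These works do not show that one step gives the correct *energy* above the threshold.

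In this paper we prove that the 1RSB energy of XORSAT is exact on an interval above $\gamma_c$, for every $K\ge3$, odd or even. To our knowledge, this was not known for any $K$ at any $\gamma>\gamma_c$. Some restriction on $\gamma$ should be necessary. The 1RSB solution is predicted to be unstable at large density [14], and such a failure has been proved in a related model [15].

## II. The model

There are $N$ variables $x_i\in\mathbb F_2$ and $M=\lfloor\gamma N\rfloor$ equations, or *checks*,
$$x_{i(a,1)}+\dots+x_{i(a,K)}=b_a .$$
All indices and all bits $b_a$ are independent and uniform. Let $U$ be the minimum number of violated checks. With $S_i=(-1)^{x_i}$ and $J_a=(-1)^{b_a}$, the Hamiltonian $\sum_a(1-J_a\prod_jS_{i(a,j)})$ of [1] has minimum $2U$. Forbidding repeated indices or repeated checks alters $O(1)$ equations in probability and affects none of our results.

We write $\mathbb E_b$ and $\mathbb P_b$ for averages over $b$ at fixed hyper-graph. "W.h.p." means with probability tending to one.

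Let $\mu$ be the largest solution of
$$\mu=K\gamma q^{K-1},\qquad q=1-e^{-\mu}.$$
A check containing a variable of degree one can always be satisfied. Removing such checks repeatedly leaves $U$ unchanged and produces the *core*. We use the following known facts [4,16], valid for $\gamma$ near $\gamma_c$:

- W.h.p. the core has $(\gamma q^K+o(1))N$ checks and, for each $d\ge2$, $(e^{-\mu}\mu^d/d!+o(1))N$ variables of degree $d$.
- Given its degrees, the core is a uniform pairing of variable half-edges with check half-edges.
- The threshold $\gamma_c$ is the zero of the excess of checks over variables,
$$r(\gamma)=\gamma q^K-(q-\mu e^{-\mu})=\mu-q-(K-1)\gamma q^K .$$

Differentiation gives $r'(\gamma)=q^K$.

At $\gamma_c$ the degree $d$ of a core variable has mean $K$, and
$$\mathbb E s^d\le h(s):=\frac{s^2}{1+(K-2)(1-s)},\qquad 0\le s\le1. \tag{1}$$
Indeed, $d-2$ has a log-concave law. Its difference with the geometric law of the same mean is therefore positive only on a bounded interval, and it annihilates affine functions. Subtracting from the convex function $j\mapsto s^j$ its chord over that interval gives (1).

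Letting $s\to0$ gives $\mathbb P(d=2)\le1/(K-1)$. Hence, at $\gamma_c$,
$$\rho:=(K-1)\mu e^{-\mu}/q\le 2/K<1. \tag{2}$$
From now on $\gamma\ge\gamma_c$ is so close to $\gamma_c$ that $\rho$ stays bounded away from 1. The constants $c,C>0$ depend only on $K$.

## III. Outline of main results

We first state the 1RSB formula. Let $t\in[0,1]$. Given $\eta_1,\dots,\eta_d\in[0,1]$, take independent $u_j$ equal to $+1$ or $-1$ with probability $\eta_j/2$ each, and to 0 otherwise. Let $n_\pm$ count the values $\pm1$, and put
$$V(\eta_1,\dots,\eta_d)=\mathbb E\,t^{\min(n_+,n_-)},\qquad f(\eta_1,\dots,\eta_d)=\frac{\mathbb E[t^{\min(n_+,n_-)};\,n_+\ne n_-]}{V(\eta_1,\dots,\eta_d)} .$$
Also put $L(x)=\ln(1-(1-t)x/2)$. The cavity equation for a law $\pi$ on $[0,1]$ is
$$\zeta\overset{\rm law}=f(\eta_1,\dots,\eta_d),\qquad \eta_j=\zeta_{j,1}\cdots\zeta_{j,K-1}. \tag{3}$$
Here the $\zeta$'s are independent with law $\pi$, and $d$ is Poisson$(\mu)$ conditioned on $d\ge1$. Let $\pi_t$ be the limit of the iteration of (3) started from $\zeta\equiv1$. With $\pi=\pi_t$, define
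$$\Phi(t)=\mathbb E\ln V(\eta_1,\dots,\eta_{{\rm Poisson}(\mu)})-(K-1)\gamma q^K\,\mathbb E L(\zeta_1\cdots\zeta_K). \tag{4}$$
The energy and the complexity are
$$e(t)=t\Phi'(t),\qquad \Sigma(t)=\Phi(t)-e(t)\ln t .$$
This is the solution of [5], with $t=e^{-2y}$ and with the identically vanishing messages removed.

**Theorem.** *For every $K\ge3$ there are $\delta_0,t_0>0$ such that the following holds for $\gamma_c<\gamma\le\gamma_c+\delta_0$. The quantities above are well defined for $0<t\le t_0$, and $\Sigma$ has a unique zero $t_*\in(0,t_0)$.*

*(i) In probability,*
$$\frac UN\longrightarrow e_{\rm gs}:=e(t_*)=\max_{0<t\le t_0}\frac{\Phi(t)}{\ln t}.$$

*(ii) In probability over the hyper-graph,*
$$\frac1N\ln\mathbb E_b\,t^{U}\longrightarrow\begin{cases}\Phi(t),&0<t\le t_*,\\ e_{\rm gs}\ln t,&t_*\le t\le1.\end{cases}$$

*(iii) With $\omega=\gamma q^K-\mu^2e^{-\mu}/2$,*
$$e_{\rm gs}\Big(1+\ln\frac{\omega}{e_{\rm gs}}\Big)=r(\gamma)\ln2+O(e_{\rm gs}^2).$$
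*In particular, as $\gamma\downarrow\gamma_c$,*
$$e_{\rm gs}\sim \frac{q^K\ln 2\;(\gamma-\gamma_c)}{\ln[1/(\gamma-\gamma_c)]}.$$

Part (i) is an equality at each fixed density. Part (iii) confirms the expansion predicted in [5]. For $K=3$, the value $q=0.883$ at $\gamma_c$ is the frozen fraction found in [1], and $q^3\ln2\approx0.478$.

The proof rests on the fact that $U$ is the least weight in the coset of $b$ modulo the image of the matrix. Every coset contains a locally optimal, or *stable*, pattern of violated checks. In Sec. VI we show that the number of stable patterns of weight $e(t)N$, divided by $2^{rN}$, grows at rate $\Sigma(t)$. This bounds $U$ from below. In Sec. VII we show that these patterns spread over the cosets almost as evenly as possible, which gives the matching upper bound. Secs. IV and V prepare the ground.

## IV. Statistical mechanics analysis: the cavity equation

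**Lemma 1.** *For small $t_0$ and $0\le t\le t_0$, the iteration of (3) converges. The derivative $\Phi'$ is obtained by differentiating (4) at fixed $\pi$, and it is Lipschitz in $t$, uniformly in $\gamma$. Moreover $\Phi(0)=-r\ln2$ and $\Phi'(0)=\omega\ge c$.*

*Proof.* Since $V\ge2^{-d}$, the partial derivatives of $f$ and $\ln V$ of order at most two are bounded by $C^d$. For $d=1$ we have $f(\eta)=\eta$. If $t=0$ and some $\eta_l=1$, then $f=1$ whatever the other arguments. Thus, for $d\ge2$ and any $l\ne j$,
$$|\partial f/\partial\eta_j|\le C^d(t+1-\eta_l). \tag{5}$$

Consider the laws with $\mathbb E(1-\zeta)\le\varepsilon$, with the Wasserstein distance $W_1$. Change the inputs of (3) one at a time. The right side of (5) is independent of input $j$, so the map has Lipschitz constant at most $\rho+C(t+\varepsilon)$. It moves the point mass at 1 by $O(t)$. For small $\varepsilon$, and then small $t_0$, it is therefore a contraction of this set into itself. This gives convergence, and also $W_1(\pi_t,\pi_s)\le C|t-s|$.

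An extra message raises $\min(n_+,n_-)$ exactly when it opposes a strict majority. Hence
$$\ln V(\eta_1,\dots,\eta_d,\eta)=\ln V(\eta_1,\dots,\eta_d)+L\big(\eta f(\eta_1,\dots,\eta_d)\big). \tag{6}$$
By (3) and (6), the first variation of (4) at $\pi_t$ in the direction $\pi'-\pi_t$ is
$$(K-1)(\mu q-K\gamma q^K)\int(\pi'-\pi_t)(d\zeta)\,\mathbb EL(\zeta\zeta_2\cdots\zeta_K)=0 .$$
The second variation is $O(W_1(\pi',\pi_t)^2)$, by the bound on mixed derivatives. The claims on $\Phi'$ follow.

At $t=0$ all $\zeta$'s equal 1, and $V=2^{1-d}$ for $d\ge1$. The derivative $\partial_t\ln V$ equals 0 for $d\le1$, equals 1 for $d=2$, and equals $d$ for $d\ge3$. Also $L(1)=-\ln2$ and $\partial_tL(1)=1$. Substitution gives $\Phi(0)$ and $\Phi'(0)$. At $\gamma_c$, $\omega$ is the density of core variables of degree at least three, so it is positive. ∎

After reducing $t_0$, the function $e(t)=\omega t+O(t^2)$ is strictly increasing. So is $\Sigma$, since $d\Sigma=-\ln t\;de$. Furthermore
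$$\Sigma=-r\ln2+e\,(1+\ln(\omega/e))+O(e^2). \tag{7}$$
For any fixed small $t_0$ we thus have $\Sigma(0+)<0<\Sigma(t_0)$ once $\delta_0$ is small. This gives $t_*$, and (7) gives part (iii).

## V. Geometry of the hyper-graph

### A. Elimination of the variables of degree two

Join two core checks whenever they share a variable of degree two. Replace each resulting component by the sum of its equations, keeping all half-edges that lead to variables of degree at least three. Flipping the eliminated variables moves violations within a component and cancels them in pairs. A component therefore costs 0 or 1 according to whether its sum is satisfied, and $U$ is unchanged.

Let $G$ be the resulting bipartite graph, with $n$ variables, $m$ checks, $D$ edges, degrees $d_v$, and $m\times n$ matrix $A$. Its right-hand side, still called $b$, is uniform, and
$$U=\min_x|Ax+b| .$$

By (2), the exploration of a component is dominated, for its first $cN$ steps, by a subcritical branching process. Component sizes thus have exponential tails, and all but $o(N)$ components are trees. A tree of $j$ checks gives one check of degree $(K-2)j+2$. W.h.p., therefore:

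- All variables, and all but $o(N)$ checks, have degree at least 3. For even $K$ all checks have even degree.
- $m-n=(r+o(1))N$, $D\ge cN$ and $\sum_ve^{cd_v}\le CN$.

We condition on such degrees. Then $G$ is a uniform pairing. It converges locally to the tree obtained by performing the same elimination on the Galton–Watson limit of the core.

We identify binary vectors with their supports. The volume ${\rm vol}(X)$ of a set of vertices, or of a subgraph, is the sum of the degrees in $G$ of its vertices. By Cauchy–Schwarz,
$${\rm vol}(X)\le C\sqrt{|X|N} \tag{8}$$
for every vertex set $X$. For a subgraph $T$, we write $|T|$ for its number of edges.

### B. Small subgraphs

Fix a small $\lambda>0$. For a subgraph $F$ containing all vertices, define
$$W_F(v)=\sum_{T}\lambda^{|T|},\qquad \Psi_F(v)=\sum_T\lambda^{|T|}e^{2\lambda{\rm vol}(T)}.$$
Both sums run over the trees $T\subset F$ containing $v$, including $v$ alone.

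**Lemma 2.** *(a) There is $\alpha_0>0$ such that w.h.p. every subgraph with $s\le\alpha_0N$ vertices has at most $1.01s$ edges. (b) For small $\lambda$, $\mathbb E\sum_v(\Psi_G(v)^2-1)\le C\lambda N$.*

*Proof.* Give a subgraph $Q$ the weight $e^{c_0{\rm vol}(Q)}$, with $c_0$ small. On a vertex set $X$ there are at most $c_0^{-2k}e^{c_0{\rm vol}(X)}$ ways to select $2k$ half-edges. Two given sets of $k$ half-edges on opposite sides are paired with each other with probability $1/\binom Dk$. The expected total weight of the subgraphs with $s$ vertices and $k$ edges is thus at most
$$(CN/s)^s(Ck/N)^k. \tag{9}$$
For $k=\lfloor1.01s\rfloor+1$ this is at most $[C(s/N)^{0.01}]^s$. Summing over $s\le\alpha_0N$ proves (a).

By (9), the connected subgraphs with $k$ edges have expected total weight at most $NC^{k+1}$. Taking the union of two trees gives
$$\Psi_G(v)^2\le\sum_{Q\ni v,\ Q\text{ connected}}(4\lambda)^{|Q|}e^{4\lambda{\rm vol}(Q)}.$$
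Summed over $v$, the terms with $|Q|\ge1$ have expectation $O(\lambda N)$. Also $\sum_v(e^{4\lambda d_v}-1)=O(\lambda N)$. ∎

### C. A gap in the overlaps

Suppose that $D'$ half-edges carry signs $\sigma_h$ of mean $\theta$ and are paired uniformly with checks of degrees $d_a$. Let $\theta=(v+w)/(1+vw)$ with $|v|,|w|<1$. Then any prescribed list of parities occurs with probability at most
$$(D'+1)\prod_a\frac{1+|w|^{d_a}}2\;\prod_h\frac{1+v\sigma_h}{1+vw}. \tag{10}$$
To see this, note that independent signs of mean $w$ give these parities with probability at most the first product. This bounds the number of favourable arrangements. The total number of arrangements is at least $(D'+1)^{-1}\prod_h2/(1+\theta\sigma_h)$. Finally, $(1\pm\theta)/(1\pm w)=(1\pm v)/(1+vw)$.

Put $\theta(x)=D^{-1}\sum_id_i(-1)^{x_i}$. The next lemma is a robust form of the moment estimates in [2–4].

**Lemma 3.** *For every $\alpha>0$ there is $\varepsilon>0$ such that, for $\gamma\le\gamma_c+\varepsilon$, w.h.p. every $x$ with $|Ax|\le\varepsilon N$ satisfies one of the following: $|\theta(x)|\le\alpha$; or ${\rm vol}(x)\le\alpha N$; or $K$ is even and ${\rm vol}(x+\mathbf 1)\le\alpha N$.*

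*Proof.* Extend $x$ to the core without changing the number of odd checks. Let $\vartheta$ be its mean sign over the half-edges of the core. In (10) take $v={\rm sgn}(w)|w|^{\ell}$ with $\ell=K-1$. This covers all $\vartheta\in(-1,1)$. After summation over $x$ the bound is even in $w$, so take $0<w<1$.

At $\gamma_c$ the core has asymptotically as many checks as variables. Consider the expected number of vectors with given $\vartheta$ and given parities. By Jensen's inequality and (1), its exponential rate per core variable is at most
$$\mathbb E\ln\frac{(1+v)^d+(1-v)^d}{2(1+vw)^\ell}\le\ln\left[\frac{(1+v)^K}{(1+vw)^\ell}\cdot\frac{1+h(\frac{1-v}{1+v})}2\right]=\ln\frac{1-\dfrac{\ell v(1-v)}{1+(2\ell-1)v}}{\Big(1-\dfrac{v(1-w)}{1+v}\Big)^{\ell}} .$$
By Bernoulli's inequality this is negative provided that
$$\frac{1-w}{1+v}<\frac{1-v}{1+(2\ell-1)v}.$$
This condition reads $(2\ell-1)w^\ell<w+w^2+\dots+w^{2\ell-1}$, which is the inequality of arithmetic and geometric means.

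Fix $\alpha'>0$. The rate is uniformly negative on $\alpha'\le|\vartheta|\le1-\alpha'$. For small $\varepsilon$ it stays negative after changing $\gamma$ by $\varepsilon$ and summing over all lists of parities of weight at most $\varepsilon N$. So w.h.p. no $x$ lies in this range.

For $|\vartheta|<\alpha'$ use (10) with $v=0$. By Hoeffding's inequality, a fraction at most $2e^{-c\alpha^2N}$ of all core vectors have $|\theta|>\alpha$. The expected number of those with given parities is thus at most $\exp[(C\alpha'^K-c\alpha^2+o(1))N]$. They too are excluded when $\alpha'$ and $\varepsilon$ are small.

Finally, $|\vartheta|>1-\alpha'$ means that $x$ or $x+\mathbf 1$ has volume at most $C\alpha'N$. For odd $K$ the second case makes most checks odd, so it cannot occur. ∎

## VI. Counting stable patterns

### A. Definitions and the lower bound on the energy

A *pattern* is a set $z$ of checks. Number the checks from 1 to $m$ and break ties by the weight $\|z\|=\sum_{a\in z}(1+2^{-a})$. Distinct patterns have distinct weights, and a larger cardinality gives a larger weight.

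A *move* is a nonempty set $Y$ of variables whose incident edges form a tree. If the edges at a set $Y$ meet $k$ checks, at least $2k-{\rm vol}(Y)$ of these are met exactly once. For a move, $k={\rm vol}(Y)-|Y|+1$, and hence
$$|AY|\ge{\rm vol}(Y)/3+2. \tag{11}$$

A pattern is *stable* if $\|z+AY\|>\|z\|$ for every move. Equivalently, $\|z\cap AY\|<\|AY\|/2$ for every move. Let
$$Z_G(t)=\sum_{z\text{ stable}}t^{|z|},\qquad\nu_G(z)=\frac{t^{|z|}}{Z_G(t)}\mathbf 1\{z\text{ stable}\}.$$
The lightest element of each coset of ${\rm Im}\,A$ is stable, and a coset has at most $2^n$ elements. Therefore
$$\mathbb E_b\,t^U\le2^{n-m}Z_G(t). \tag{12}$$

Subsets of stable patterns are stable, as is familiar for coset leaders [17]. So $\nu_G$ is stochastically dominated by independent variables of density $t$.

Call a tree $T$ *dense* for a pattern $S$ if $|T|<12|S\cap T|$. We take $t_0$ so small that $2(2t_0)^{1/12}\le\lambda^4$. If $S$ is dominated by density $2t$, a given tree is dense with probability at most $\lambda^{4(|T|+1)}$. Thus
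$$\mathbb P(v\text{ lies in an $S$-dense tree with at least $R$ edges})\le\lambda^{3R+4}W_G(v). \tag{13}$$

### B. Decay of correlations

**Lemma 4.** *Let $G,G'$ have the same checks, and variables of degree at least 3. Suppose they have the same edges at all vertices at distance less than $R$ from a set $X$ of checks. Then the laws of $z\cap X$ under $\nu_G$ and $\nu_{G'}$ differ in total variation by at most*
$$\lambda^{3R+4}\sum_{a\in X}\big(W_G(a)+W_{G'}(a)\big).$$
*The same holds if both measures are conditioned to vanish on a given set of checks.*

*Proof.* We use van den Berg's swapping argument [18]. Sample $z,z'$ independently from the two measures and put $S=z\cup z'$. Call a move of either graph *live* if $|S\cap AY|\ge|AY|/2$. A move that is not live puts no restriction on subsets of $S$.

Starting from $X$, repeatedly add every set $AY$ of a live move that meets the current set. If all moves used are common to both graphs, exchange $z$ and $z'$ on the final set. This preserves $S$, stability and the product of the weights. It is thus a measure-preserving involution that exchanges $z\cap X$ with $z'\cap X$.

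Otherwise take a shortest chain of live moves $Y_1,\dots,Y_j$ from some $a\in X$ to a move that is not common. The whole chain lies in one of the two graphs and reaches distance $R$ from $X$. By minimality, each check belongs to at most two of the sets $AY_l$. By (11), the union $Q$ of the corresponding trees satisfies
$$|Q|<3\sum_l|AY_l|\le6\sum_l|S\cap AY_l|\le12|S\cap Q| .$$
A spanning tree of $Q$ is therefore dense, contains $a$, and has at least $R$ edges. Now apply (13). ∎

### C. Identification with the 1RSB formula

**Lemma 5.** *For $0<t\le t_0$, $N^{-1}\ln(2^{n-m}Z_G(t))\to\Phi(t)$ in probability. For $t<t_0$ and $z\sim\nu_G$, $|z|/N\to e(t)$ in probability.*

*Proof.* We first compute the mean $\langle|z|\rangle$. For a vertex $v$, let $G_{v,R}$ consist of the variables within distance $R$ of $v$, with all their edges and checks. For fixed $R$, w.h.p. this is a tree for all but $o(N)$ vertices. On a tree every flip splits into moves with disjoint effects, so each coset contains exactly one stable pattern. The measure $\nu$ is then the law of the coset of $b$ under the weight $t^{U(b)}$.

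*Step 1: dynamic programming.* Minimization on a tree gives the messages
$$u_{a\to i}=(-1)^{b_a}\prod_{j\ne i}{\rm sgn}\,h_{j\to a},\qquad h_{j\to a}=\sum_{a'\ne a}u_{a'\to j}.$$
Each message is the cost of value 1 minus the cost of value 0 in the corresponding branch. Joining branches raises the minimum by $\Delta_i=\min(n_+,n_-)$ at a variable. At a check it raises the minimum by $\Delta_a=\mathbf 1\{(-1)^{b_a}\prod_j{\rm sgn}\,h_{j\to a}=-1\}$. These shifts depend only on the coset of $b$.

Weight each branch by $t$ raised to its minimum. Its message is then symmetric in law. The probability that the message is nonzero is transformed by a product at checks and by $f$ at variables, starting from 1 at the leaves. Consequently
$$\langle\Delta_i\rangle=t\,\partial_t\ln V(\eta_1,\dots,\eta_{d_i}),\qquad\langle\Delta_a\rangle=t\,\partial_tL(\zeta_1\cdots\zeta_{d_a}), \tag{14}$$
where the derivatives are taken at fixed incoming probabilities.

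Now take $b=z$ stable, so that $x=0$ is optimal. Put $I_{ai}=\mathbf 1\{u_{a\to i}=-1\}$ and $h^-=\max(-h,0)$. Evaluating the optimum at a variable, at a check and at an edge gives
$$\Delta_i=\sum_aI_{ai},\qquad\Delta_a=z_a+\sum_ih_{i\to a}^-,\qquad\Delta_a=h^-_{i\to a}+I_{ai}.$$
Eliminating $h^-$, we obtain
$$\Delta_i=\sum_aI_{ai},\qquad z_a=\sum_iI_{ai}-(d_a-1)\Delta_a. \tag{15}$$

*Step 2: transfer to $G$.* We have $I_{ai}=1$ exactly when $|z+\{a\}+AY|<|z|$ for some $Y$ that is empty or is a move adjacent to $a$ and avoiding $i$. By (11), the tree formed by $a$ and the edges at $Y$ is then $z$-dense.

Restricting to trees with fewer than $\ell$ edges defines a local function $I^\ell_{ai}$. By (13), this changes the mean by at most $\lambda^{3\ell}\Psi_G(a)$. Lemma 4 compares the mean of $I^\ell_{ai}$ in $G$ with its means in $G_{i,R}$ and $G_{a,R}$, and does the same for $z_a$.

Each error is at most 1. By Lemma 2(b) and the exponential moment of the degrees, the expected average error over the edges vanishes when $N\to\infty$, then $R\to\infty$, then $\ell\to\infty$. Summing (15), with each term evaluated in its own ball, gives
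$$\langle|z|\rangle_G=\sum_i\langle\Delta_i\rangle_{G_{i,R}}-\sum_a(d_a-1)\langle\Delta_a\rangle_{G_{a,R}}+\text{error}, \tag{16}$$
where $\lim_R\limsup_N\mathbb E|\text{error}|/N=0$.

*Step 3: the limit.* On the limiting tree of $G$, the recursion is (3) with $d\ge2$, and each $\eta$ is a product of a random number of factors, with finite mean. By (5), this map is also a contraction near $\zeta\equiv1$, after reducing $t_0$. Unfolding the steps with $d=1$ in (3), which terminates by (2), identifies its fixed point as the law $\pi_t$ conditioned on $d\ge2$. Hence the inputs in (14) converge to those given by $\pi_t$ as $R\to\infty$.

Consider a check of $G$ made of $j$ core checks and $j-1$ variables of degree two. We have $f(\eta)=\eta$ and $\ln V(\eta,\eta')=L(\eta\eta')$. So each of these $2j-1$ vertices enters (4) through the same quantity $L(\zeta_1\cdots\zeta_{d_a})$. Their total coefficient is $(j-1)-(K-1)j=-(d_a-1)$, as in (16). By Lemma 1, $\langle|z|\rangle/N\to e(t)$.

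Integrating with respect to $dt/t$, using $\langle|z|\rangle\le tm$, gives $N^{-1}\ln Z_G\to\Phi(t)-\Phi(0)$. Also $2^{n-m}=e^{N\Phi(0)+o(N)}$. The limit is differentiable, so Chernoff's bound gives the concentration of $|z|$. ∎

## VII. Distribution of the stable patterns among the cosets

We need the probability that two independent samples of $\nu_G$ lie in the same coset. The difficulty is that conditioning on them biases $G$, both through stability and through the factor $1/Z_G$. We show that this bias can be confined to a small set of edges.

### A. Exposing few edges

Let $p_a(G)=\nu_G(z_a=1\mid z_{a'}=0\text{ for all }a'<a)$. Then $p_a\le t$ and
$$1/Z_G=\nu_G(\emptyset)=\prod_a(1-p_a(G)).$$
Given $G$, sample $z\sim\nu_G$ and independent $\xi_a$ uniform on $(p_a(G),1]$. The density of $(G,z,\xi)$ is proportional to
$$t^{|z|}\,\mathbf 1\{z\text{ is stable in }G\}\prod_a\mathbf 1\{\xi_a>p_a(G)\}. \tag{17}$$
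The graph now enters only through indicators. We certify them one at a time, in the spirit of lazy perfect sampling [19] and of algorithms with low revealment [20].

To *open* a vertex is to expose all its edges. A *completion* of an exposed graph $F$ is a full pairing containing $F$.

**Lemma 6.** *There is an exploration, whose decisions depend only on $z$, $\xi$ and the edges already exposed, after which the indicators in (17) equal 1 in every completion. It opens at most $C\lambda N$ vertices in expectation.*

*Proof.* There are three stages. Write $F$ for the graph currently exposed.

*Stage 1.* As long as some unopened $v$ has $\Psi_F(v)>2$, open it. Call the result $F_0$. Since $\Psi_F\le\Psi_G$, Lemma 2(b) bounds the expected number of opened vertices by $C\lambda N$. We claim that every completion $G'$ of $F_0$ satisfies
$$W_{G'}(v)\le\Psi_{F_0}(v)\le\Psi_G(v)\quad\text{for all }v. \tag{18}$$
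Use induction on the maximal size of the trees counted. A tree containing $v$ consists of its component $T_0$ in $F_0$ and of smaller trees attached through unexposed edges. These edges lead to unopened vertices, where $\Psi_{F_0}\le2$. The sum over all attachments is thus at most $(1+2\lambda)^{{\rm vol}(T_0)}$, which proves (18).

*Stage 2.* As long as a $z$-dense tree of $F$ has an unopened vertex, open that vertex. By (13) and Lemma 2(b), the expected number opened is $O(\lambda N)$.

At the end, every $z$-dense tree $T$ of any completion lies in $F$. Otherwise each component of $T\cap F$ would contain an unopened vertex and so would not be dense. Summing over the components would show that $T$ is not dense either.

By (11), a move that violates stability forms a dense tree. In a completion, such a move would therefore be exposed, and so would be present in $G$. Hence $z$ is stable in every completion.

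*Stage 3.* For each check $a$ and for $R=0,1,\dots$, consider all pairings $G'$ that contain $F_0$ and the edges of $G$ at the vertices at distance less than $R$ from $a$. Stop if $\xi_a>p_a(G')$ for all of them. Otherwise open the vertices at distance $R$ and continue. This terminates, since $p_a$ depends only on the component of $a$.

By Lemma 4 and (18), all these pairings satisfy
$$|p_a(G')-p_a(G)|\le2\lambda^{3R+4}\Psi_G(a).$$
Given $G$, the test at radius $R$ thus fails with probability at most $4\lambda^{3R+4}\Psi_G(a)$. There are at most $\lambda^{-R}\Psi_G(a)$ vertices at distance $R$. The expected number opened is at most $C\lambda^4\,\mathbb E\sum_a\Psi_G(a)^2=O(\lambda N)$. ∎

### B. Solutions in a random completion

Call a check *exceptional* if it has degree less than 3 or a double edge. W.h.p. there are $o(N)$ of them.

**Lemma 7.** *Let $\alpha>0$ be small enough, depending only on $K$. Let $F$ consist of all edges at a set $B$ of checks, with ${\rm vol}(B)\le\min(\alpha D,\alpha_0N/2)$. Suppose $F$ has the property in Lemma 2(a) and $B$ has $o(N)$ exceptional checks. Then, for every pattern $g$, a uniform completion of $F$ satisfies*
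$$\mathbb E\,\#\{x:Ax=g,\ |\theta(x)|\le\alpha\}\le2^{n-m+o(N)} .$$

*Proof.* Discard the exceptional equations of $B$, and call the remaining set $B_0$.

*Step 1: a rank bound.* For a set $X$ of variables, let $\mathcal W$ be the space of subsets of $B_0$ whose rows sum to a vector supported in $X$. We claim that
$$\dim\mathcal W\le\tfrac34|X|. \tag{19}$$
Let $B'$ be the union of these subsets, and put $k={\rm vol}(B')\ge3|B'|$. Let $X'$ and $O$ be the neighbours of $B'$ inside and outside $X$. By Lemma 2(a),
$$0.99k\le k/3+|X'|+|O|. \tag{20}$$
Each variable of $O$ has at least two edges to $B'$, so $|O|\le(k-|X'|)/2$. Then (20) gives $k\le3.2|X|$.

Next, $\mathcal W$ is the left kernel of the $B'\times O$ submatrix. A row basis of this submatrix omits $\dim\mathcal W$ checks and meets every column. Hence $|O|\le k-3\dim\mathcal W$. Now (20) gives $3\dim\mathcal W\le|X|+0.35k$, which proves (19).

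*Step 2: a Gaussian tail.* The case $X=\emptyset$ shows that the rows of $B_0$ are independent. Their equations thus have $2^{n-|B|+o(N)}$ solutions. Let $x$ be a uniform one. By (19), the coordinates in any set $X$ have rank at least $|X|/4$ on the solution space.

Let $\theta'(x)$ be the mean sign of the unexposed variable half-edges. Condition on $\theta'(x)=\theta'$, and let $m_i$ be the conditional mean of $(-1)^{x_i}$. By Cauchy–Schwarz, $\sum_im_i^2\ge c\theta'^2N$.

Choose linearly independent coordinates greedily, in decreasing order of $m_i^2$. The chosen set $I$ contains at least a quarter of every initial segment, so $\sum_Im_i^2\ge\frac14\sum_im_i^2$. Before conditioning, the coordinates in $I$ are independent fair bits. Data processing, superadditivity of relative entropy and Pinsker's inequality now give
$$-\ln\mathbb P(\theta'(x)=\theta')\ge\sum_{i\in I}m_i^2/2\ge c\theta'^2N .$$

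*Step 3: the unexposed checks.* By (10) with $v=0$, these are all satisfied with probability at most $2^{-(m-|B|)}e^{m|\theta'|^3+o(N)}$. Moreover $|\theta(x)|\le\alpha$ implies $|\theta'|\le4\alpha$. The expectation is therefore at most
$$2^{n-m+o(N)}\sum_{|\theta'|\le4\alpha}\exp(m|\theta'|^3-c\theta'^2N).$$
For small $\alpha$, each of the at most $D+1$ terms is at most 1. ∎

### C. The second moment

We now fix the constants in order:

1. Choose $\alpha\le\alpha_0/2$ as in Lemma 7, and then $\varepsilon$ as in Lemma 3.
2. Choose $\lambda$ small in terms of $\alpha$.
3. Choose $t_0$ to meet the earlier requirements and $2e(t_0)<\varepsilon$.
4. Choose $\delta_0\le\varepsilon$ as in Sec. IV.

**Lemma 8.** *For $0<t<t_0$, with probability at least $1/2$ over $G$,*
$$\mathbb P_b\big(U\le(e(t)+o(1))N\big)\ge e^{-o(N)}\min(1,e^{N\Sigma(t)}). \tag{21}$$

*Proof.* Let $\Gamma(z)$ be the set of vertices lying in a connected subgraph that has both a cycle and a $z$-dense spanning tree. Such a vertex either has a cycle in its $R$-neighbourhood or lies in a dense tree with at least $R$ edges. By (13), $\mathbb E|\Gamma(z)|=o(N)$.

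Call $(z,\xi)$ *good* if the exploration opens at most $\sqrt\lambda N$ vertices, $|z|=(e(t)+o(1))N$, and $|\Gamma(z)|=o(N)$. The $o(\cdot)$ terms are fixed sequences chosen to decay slowly enough. By Lemmas 5 and 6, the pair is good with probability at least $0.9$.

Let $\tilde\nu(z)\le\nu_G(z)$ be the probability, given $G$, of obtaining $z$ as part of a good pair. With probability at least $1/2$, the measure $\tilde\nu$ has mass at least $1/2$, the conclusions of Lemmas 2(a), 3 and 5 hold, and $G$ has $o(N)$ exceptional checks. In fact these events hold together with probability at least $0.8-o(1)$. We restrict to them and estimate
$$Q=\sum_{z,z'}\tilde\nu(z)\tilde\nu(z')\,\#\{x:Ax=z+z'\}.$$
Since $|z+z'|\le\varepsilon N$, Lemma 3 applies to every $x$ counted.

*Vectors with $|\theta(x)|\le\alpha$.* Sample $(z,\xi)$ and $(z',\xi')$ independently given $G$, and run both explorations. Let $B$ be the set of checks with an exposed edge, and open all of them. By (17) and Lemma 6, the joint density is constant on the completions of the exposed graph. The explorations also run identically on all these completions. Hence, given the two samples and the exposed graph, $G$ is a *uniform* completion.

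If both samples are good, two applications of (8) give ${\rm vol}(B)\le C\lambda^{1/8}N$. So Lemma 7 applies, its hypotheses being conditions on the exposed graph alone. By Markov's inequality, outside a further event of probability $o(1)$, this part of $Q$ is at most $2^{n-m+o(N)}$.

*Vectors with ${\rm vol}(x)\le\alpha N$.* Consider a connected component of the graph formed by the edges at $x$, and let $Y$ be its set of variables. The patterns $z$ and $z'$ partition $AY$. Both are stable, so $Y$ is not a move, and the component contains a cycle.

By Lemma 2(a), the component has at least $(0.99-\frac13){\rm vol}(Y)$ checks. The count preceding (11) then gives $|AY|>{\rm vol}(Y)/6$. So a spanning tree of the component is dense for $z$ or for $z'$.

It follows that $x\subset\Gamma(z)\cup\Gamma(z')$, and hence $|x|=o(N)$. There are $e^{o(N)}$ such vectors, and $(z,x)$ determines $z'$. This part of $Q$ is therefore at most
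$$e^{o(N)}\max_z\tilde\nu(z)\le e^{o(N)}\,t^{e(t)N}/Z_G=2^{n-m}e^{-N\Sigma(t)+o(N)} .$$
For even $K$ we have $A\mathbf 1=0$, so the third case of Lemma 3 contributes the same amount.

Finally, let $\phi(b)=\sum_z\tilde\nu(z)\,\#\{x:Ax+z=b\}$. Then $\sum_b\phi(b)\ge2^{n-1}$ and $\sum_b\phi(b)^2=2^nQ$. By Cauchy–Schwarz,
$$\mathbb P_b(\phi>0)\ge2^{n-m}/(4Q).$$
Since $\phi(b)>0$ implies $U\le(e(t)+o(1))N$, this proves (21). ∎

## VIII. The ground-state energy

We return to the original model and finish the proof of the Theorem. Replacing one equation changes $U$ by at most 1, and $\ln\mathbb E_bt^U$ by at most $\ln(1/t)$. By the bounded differences inequality, deviations of order $N$ from their means have exponentially small probability.

*Lower bound.* Jensen's inequality, (12) and Lemma 5 give, w.h.p.,
$$t^{\mathbb E_bU}\le\mathbb E_bt^U\le e^{N\Phi(t)+o(N)}. \tag{22}$$
Hence $\liminf\mathbb EU/N\ge\Phi(t)/\ln t$ for every $t\le t_0$. At $t=t_*$ the right side equals $e(t_*)$.

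*Upper bound.* At $t=t_*$, Lemma 8 shows that $U\le(e(t_*)+o(1))N$ with probability at least $e^{-o(N)}$. As in Frieze's argument [21], concentration then forces $\limsup\mathbb EU/N\le e(t_*)$. This proves (i).

*The Laplace transform.* For $t\le t_*$ we have $\Sigma(t)\le0$. So (21) gives, with probability at least $1/2$,
$$\mathbb E_bt^U\ge e^{N[e(t)\ln t+\Sigma(t)]-o(N)}=e^{N\Phi(t)-o(N)}.$$
Concentration and (22) give the first line of (ii). For $t_*\le t\le1$, Jensen's inequality gives
$$t^{\mathbb E_bU}\le\mathbb E_bt^U\le\big(\mathbb E_bt_*^U\big)^{\ln t/\ln t_*}.$$
Both bounds equal $\exp(Ne_{\rm gs}\ln t+o(N))$ w.h.p. This proves (ii). Part (iii) was obtained in Sec. IV. ∎

## IX. Conclusions

For every $K\ge3$, one step of replica symmetry breaking gives the exact ground-state energy of random $K$-XORSAT on an interval above the SAT/UNSAT transition. The proof also gives the cavity quantities a combinatorial meaning. The potential $\Phi$ is, up to a constant, the free energy of the stable patterns. The Parisi parameter marks the point where these patterns become as numerous as the cosets.

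We have not computed the width $\delta_0$, and the constants in our argument would make it small. Reaching the instability predicted in [14], and treating positive temperature, remain open. The exposure argument of Sec. VII A uses little beyond monotonicity and decay of correlations. It may offer, in other models too, an alternative to conditioning on local neighbourhood statistics as in [12].
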